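# The ℓ-torsion conjecture over global function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ℓ-torsion in the class group of a global function field of bounded degree has size $O(\mathrm{Disc}^{\varepsilon})$, for every ℓ and every finite constant field. We also prove the discriminant multiplicity conjecture for tame Galois extensions of $\mathbb F_q(x)$, and the upper bound in the weak Malle conjecture for every $q$ prime to the order of the group. All three follow from one theorem that counts polynomial solutions of bounded systems of equations. One step of its proof, a Frobenius descent, adapts a device from Wu's list decoder.

## 1. Results

Throughout, $k=\mathbb F_q$ is a fixed field of characteristic $p$, and $K=k(x)$. Implied constants may depend on $q$.

The ℓ-torsion conjecture of Brumer–Silverman, Duke and Zhang [BS, Du, Z] predicts that $|\mathrm{Cl}(F)[\ell]|\ll \mathrm{Disc}(F)^\varepsilon$ for number fields $F$ of fixed degree. We prove its function field form.

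**Theorem A.** Let $d,\ell\ge1$ and $\varepsilon>0$. Let $C/k$ be a smooth, projective, geometrically connected curve of genus $g$ with a nonconstant map to $\mathbb P^1$ of degree at most $d$. Then
$$|\mathrm{Pic}^0(C)[\ell]|\ll_{d,\ell,\varepsilon}q^{\varepsilon g}.$$

Here $\mathrm{Pic}^0(C)$ is the group of $k$-rational divisor classes of degree zero. We allow $p\mid\ell$ and wild ramification. Applied to finitely many constant fields, the theorem covers all extensions of bounded degree of a fixed global function field.

**Theorem B.** Let $G$ be a finite group and let $b\in k[x]$ be squarefree. The number of tame Galois extensions of $K$ with group $G$ that are unramified outside $b$ and $\infty$ is $\ll_{G,\varepsilon}q^{\varepsilon\deg b}$.

For a transitive group $G\le S_m$ with $m\ge 2$, let $1/a(G)$ be the minimum of $m-\#\{\text{cycles of }\gamma\}$ over $1\ne\gamma\in G$.

**Corollary.** If $p\nmid|G|$, the number of degree $m$ extensions of $K$ with Galois group $G\le S_m$ and discriminant of norm at most $X$ is $\ll_{G,\varepsilon}X^{a(G)+\varepsilon}$.

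*Proof.* Each ramified finite prime divides the discriminant at least $1/a(G)$ times. So their monic product $b$ satisfies $q^{\deg b}\le X^{a(G)}$, and there are $O(X^{a(G)})$ such $b$. Apply Theorem B to the Galois closures, each of which has boundedly many intermediate fields. ∎

This is the upper bound predicted by Malle [M].

### Previous results

The trivial bounds in Theorem A are $\ell^{2g}$ and the class number. For $\ell=2$, Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao [BSTTTZ, Theorem 7.1] obtained $\ll_d q^{(1-1/d)g}$. Gillibert, Hallouin and Levin [GHL] obtained improvements over small fields for 3-torsion of hyperelliptic curves and 2-torsion of trigonal curves. For number fields, Ellenberg and Venkatesh [EV] saved a small power of the discriminant under GRH.

To my knowledge, the full conjecture was known only in cases governed by genus theory, such as ℓ-extensions (see [KW]). It was open over a fixed $\mathbb F_q$ even for 3-torsion of hyperelliptic curves. Theorem A says that the ℓ-rank is $o(g)$. Setayesh and Tsimerman [ST] showed that it can have order $g/\log g$.

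Ellenberg, Tran and Westerland [ETW] proved the Corollary for $q$ sufficiently large in terms of $G$. Landesman–Levy [LL] and Santens [Sa] obtained much more precise counts, again for large $q$. For small $q$ only special groups had been treated; see the introduction of [ETW].

Our proofs give no explicit rate in the $o(g)$, and they do not apply to number fields.

### The counting theorem

A *system of complexity $c$ and height $n\ge1$* consists of

- polynomials $F_1,\dots,F_s\in k[x][X_1,\dots,X_N]$, with $s,N\le c$, of total degree at most $c$ in $X$ and degree at most $cn$ in $x$;
- degree bounds $n_1,\dots,n_N\le n$.

Put $V=\bigoplus_i k[x]_{\le n_i}$. A *solution* is an $f\in V$ with $F(f)=0$. With $J=(\partial F_a/\partial X_i)$, its *tangent space* is
$$\mathrm{Tan}_f=\{v\in V:J(f)v=0\}.$$

**Theorem C.** For every system of complexity $c$ and height $n$, and every integer $t\ge0$,
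$$\#\{\text{solutions } f:\dim_k\mathrm{Tan}_f\le t\}\ll_{c,\varepsilon}q^{t+\varepsilon n}.$$

Bézout's theorem gives only $q^te^{O_c(n)}$.

### Origin of the method

Wu's list decoder [W] first solves a key equation and uses the result as new coordinates, in which the unknown is short. It then interpolates with multiplicities in those coordinates. For binary BCH codes it gains further by working over $k[x^2]$. Our Frobenius descent (§3.2) adapts this last device. Our key equation (§3.3) and interpolation in the resulting coordinates (§3.4) loosely resemble the first two.

Using unknown derivatives as interpolation variables is an idea from the Reed–Solomon decoder of Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ]. The logarithmic gain in §3.5 appears there, and earlier in the jet differentials of Green–Griffiths and Demailly [GG, De]. We phrase interpolation as a Bombieri–Pila determinant argument [BP]. The generic solution in §3.1 is in the spirit of Hrushovski's pseudofinite dimensions [H]. No theorem from these papers is used.

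## 2. Reduction to stiff solutions

Extend $\deg$ to $K$ by $\deg(a/b)=\deg a-\deg b$, and to vectors and matrices by taking maxima.

Fix $0<\varepsilon\le1$. In a system with all $n_i=n$, call a solution $f$ *stiff* if $J(f)v\ne0$ for every nonzero $v\in k[x]^N$ with $\deg v\le(1+\varepsilon)n$.

**Proposition.** For fixed $c$ and $\varepsilon$, the number of stiff solutions is at most $q^{o(n)}$, uniformly in the system.

*Proof of Theorem C from the Proposition.* Each step below keeps the complexity bounded.

*Step 1: we may take $t=0$.* Since $\dim V\le 2cn$, assume $t\le2cn$. Choose $a_1,\dots,a_N\in k[x]_{\le n+t}$ at random. Let $h(v)\in k^{t+1}$ list the coefficients of $x^n,\dots,x^{n+t}$ in $\sum a_iv_i$.

For $0\ne v\in V$, the vector $h(v)$ is uniformly distributed. Indeed, if $\deg v_i=e\ge0$, its dependence on the coefficients of $x^{n-e},\dots,x^{n-e+t}$ in $a_i$ is triangular and invertible. So $h$ is injective on a given subspace of dimension at most $t$ with probability at least $1/2$. Fix $h$ that is injective on $\mathrm{Tan}_f$ for at least half of the solutions being counted.

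For each of the $q^{t+1}$ polynomials $z$ of degree at most $t$, adjoin unknowns $u,u'$ of degree less than $n$ and the equation
$$\sum a_iX_i=u+x^nz+x^{n+t+1}u'.$$
Each $f$ extends to a solution of exactly one of these systems, and the new tangent space is $\mathrm{Tan}_f\cap\ker h$.

*Step 2: we may take all $n_i=n$.* Set unknowns with $n_i<0$ to zero. For the others, adjoin the equations $X_i'=x^{n-n_i}X_i$, and give both $X_i$ and $X_i'$ the bound $n$. Solutions and tangent spaces are unchanged.

*Step 3.* Take $\varepsilon\le1/2$ and $n$ large, and put $n'=\lfloor(1-\varepsilon)n\rfloor$. Write $f=f_0+f_1$, where $f_0$ consists of the terms of degree greater than $n'$. There are at most $q^{N(\varepsilon n+1)}$ choices of $f_0$.

The system $F(f_0+X)=0$ has height $n'$. If $\mathrm{Tan}_f=0$, then $f_1$ is a stiff solution of it, because $(1+\varepsilon)n'\le n$. The total count is therefore at most $q^{N\varepsilon n+o(n)}$, and $\varepsilon$ is arbitrary. ∎

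## 3. Proof of the Proposition

Suppose it fails. Then there is $\gamma>0$ such that, for infinitely many $n$, some system of complexity $c$ and height $n$ has a set $\mathcal L_n$ of at least $q^{2\gamma n}$ stiff solutions. We may assume that $N$ and $s$ do not depend on $n$.

We will show that the abundance of solutions makes a positive proportion of the derivatives of a generic solution algebraically independent. Stiffness will force that proportion to be zero.

### 3.1 A generic solution

Let $\Omega=\bigsqcup_n\mathcal L_n$. Call $S\subseteq\Omega$ *thin* if $\sup_n q^{-\gamma n}|S\cap\mathcal L_n|<\infty$. Thin sets form a proper ideal, so some ultrafilter on $\Omega$ contains no thin set. Call its members *large*.

Let $L$ be the field of functions $\Omega\to K$ modulo equality on large sets. Let $L_0$ be the subfield represented by functions that depend only on $n$. The coefficients of the systems define elements of $L_0$, and the identity function defines $f\in L^N$.

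The Hasse derivatives on $K$ are defined by $a(x+\tau)=\sum_j D_j(a)\tau^j$. They act pointwise on $L$ and preserve $L_0$.

**Lemma 1.**

1. The extension $L/L_0$ is separable.
2. Suppose $\phi_1,\dots,\phi_M:\Omega\to K$ are linearly independent over $L_0$, and $S$ is large. Then for some $n$ there are $f^{(1)},\dots,f^{(M)}\in S\cap\mathcal L_n$ with $\det(\phi_a(f^{(b)}))\ne0$.

*Proof.* (1) Let $\phi_i\in L$ be linearly independent over $L_0$, and suppose $\sum c_i\phi_i^p=0$ with $c_i\in L_0$. Since $K=\bigoplus_{a<p}x^aK^p$, we can write $c_i=\sum_a x^ac_{ia}^p$ with $c_{ia}\in L_0$. Then $\sum_a x^a(\sum_i c_{ia}\phi_i)^p=0$. Each inner sum vanishes, so all $c_{ia}=0$. This is Mac Lane's criterion for separability.

(2) Otherwise, for each $n$ choose a nonzero $K$-linear relation among the $\phi_a$ on $S\cap\mathcal L_n$. Together these give a nonzero relation over $L_0$. ∎

### 3.2 Frobenius descent

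Put $Y_j=D_jf\in L^N$, and define
$$r(j)=\operatorname{trdeg}_{L_0}L_0(Y_0,\dots,Y_{j-1}),\qquad \theta=\inf_{e\ge0} r(p^e)/p^e.$$

Let $Q$ be a power of $p$. On $\mathcal L_n$, write $f_i=\sum_{a<Q}x^ag_{ia}^Q$ with $g_{ia}\in k[x]_{\le n/Q}$. Taylor expansion gives
$$Y_{i,Ql+j}=\sum_{a=j}^{Q-1}\binom aj x^{a-j}(D_lg_{ia})^Q\qquad(0\le j<Q,\ l\ge0).\tag{1}$$
For each $l$ this change of variables is unitriangular. Hence $r(Ql)$ is the transcendence degree of the elements $D_{l'}g_{ia}$ with $l'<l$.

Any finite generating set of a separable extension contains a separating transcendence basis [La, VIII §4]. So we can choose such a basis $u_1,\dots,u_{r(Q)}$ for $L_0(g_{ia})/L_0$ among the $g_{ia}$. Each remaining $g=g_{ia}$ satisfies a polynomial equation $G_g(u,g)=0$ over $L_0$ with
$$s_g:=\frac{\partial G_g}{\partial g}(u,g)\ne0.$$
Let $A\ge1$ be an integer exceeding the total degrees of all the $G_g$.

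**Lemma 2.**

1. $\theta\ge\gamma$.
2. For $l\ge1$, each $D_lg_{ia}$ is an $L_0$-linear combination of products of the following form: a monomial of degree at most $A(2l-1)$ in the $g$'s and the $1/s_g$, times a monomial $\prod_\nu D_{l_\nu}u_{b_\nu}$ with $l_\nu\ge1$ and $\sum l_\nu\le l$.
3. $r(j)/j\to\theta$ as $j\to\infty$.

*Proof.* (1) The conditions $G_g=0$ and $s_g\ne0$ hold on a large set $S$. On $S\cap\mathcal L_n$, the tuple $u$ takes at most $q^{r(Q)(n/Q+1)}$ values. Given $u$, each other $g$ is a root of a nonzero polynomial of degree less than $A$. So $|S\cap\mathcal L_n|=O(q^{r(Q)n/Q})$. Since $S$ is not thin, $r(Q)/Q>\gamma$.

(2) The claim is trivial for the $u_b$. For any other $g$, apply $D_l$ to $G_g(u,g)=0$. This writes $s_gD_lg$ as an $L_0$-linear combination of products of fewer than $A$ derivatives of $u$ and $g$. The orders in each product sum to at most $l$, and $D_lg$ does not occur.

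Substitute inductively for the factors $D_{l_\nu}g$ with $1\le l_\nu<l$. These satisfy $\sum(2l_\nu-1)\le2l-2$, whether there are none, one, or several. The resulting degree is at most $A+A(2l-2)$.

(3) Given $\eta>0$, choose $Q$ with $r(Q)\le(\theta+\eta)Q$. By part (2), $r(Q(l+1))-r(Ql)\le r(Q)$. Hence $\limsup r(j)/j\le\theta+\eta$.

If $j$ is a positive multiple of $Q$, choose a power $Q'$ of $p$ with $j\le Q'<pj$. Then
$$\theta Q'\le r(Q')\le r(j)+(\theta+\eta)(Q'-j).$$
So $r(j)\ge(\theta-p\eta)j$. Since $r$ is nondecreasing and $\eta$ is arbitrary, the claim follows. ∎

### 3.3 The key equation

**Lemma 3.** Let $f\in\mathcal L_n$. There are an $N\times s$ matrix $B$ over $k[x^{-1}]$ and an $N\times N$ matrix $\Lambda$ over $k[x]$ such that
$$\Lambda(0)=I,\qquad \deg\bigl(BJ(f)-\Lambda\bigr)\le-(1+\varepsilon)n.$$
Moreover $\deg\Lambda\le2cn$, and $x^{(2c+2)n}B$ has polynomial entries.

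*Proof.* Put $b=\lfloor(1+\varepsilon)n\rfloor$. We have $\deg J(f)\le2cn$. By stiffness, $v\mapsto J(f)v$ is a $k$-linear injection from $k[x]_{\le b}^N$ into $k[x]^s_{\le(2c+2)n}$. So the map $v\mapsto v(0)$ factors through it.

Every linear functional on the target sends $y$ to the constant coefficient of $\beta y$, for some row $\beta$ of polynomials in $x^{-1}$ of degree at most $(2c+2)n$. Thus there is a matrix $B$ of such rows for which the constant coefficient of $BJ(f)v$ equals $v(0)$ whenever $\deg v\le b$.

Take $v$ to be $x^a$ times a basis vector, for $0\le a\le b$. We find that $BJ(f)$ has constant coefficient $I$ and no terms in $x^{-1},\dots,x^{-b}$. Let $\Lambda$ be its polynomial part. ∎

Choose $B$ and $\Lambda$ for every point of $\Omega$. The matrix $\Lambda$ is invertible over $K$ because $\Lambda(0)=I$. For $j\ge1$ define
$$Z_j=\Lambda Y_j,\qquad P_j=BJ(f)Y_j,\qquad E_j=Z_j-P_j.$$

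Call the entries of $f$, $B$ and $\Lambda^{-1}$ the *base elements*. There are $N_0=N+Ns+N^2$ of them. Put $\delta=x^{(2c+2)n}\det\Lambda\neq0$. Since $\deg Y_j\le n$, there is $C_0\ge1$, depending only on $c$, such that the following hold on $\mathcal L_n$ for all $j\ge1$.

**(a)** The function $\delta$, its product with any base element, and the entries of $Z_j$ take values in $k[x]_{\le C_0n}$.

**(b)** $\deg P_j\le C_0n$ and $\deg E_j\le-\varepsilon n$.

Now take the coefficient of $\tau^j$ in $F(x+\tau,\sum_iY_i\tau^i)=0$. The terms containing $Y_j$ sum to $J(f)Y_j$. Every other term is an element of $L_0$ times at most $c$ entries of vectors $Y_i$, with indices less than $j$ that sum to at most $j$. Multiplying by $B$, and substituting $Y_i=\Lambda^{-1}Z_i$ for $i\ge1$, gives:

**(c)** Each entry of $P_j$ is an $L_0$-linear combination of products of at most $c+1$ base elements and one entry from each of $Z_{j_1},\dots,Z_{j_t}$. Here $t\ge0$, $1\le j_\nu<j$ and $\sum j_\nu\le j$.

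So $Z_j$ has polynomial entries, yet it has negative degree up to terms built from lower derivatives.

### 3.4 Interpolation

Consider formal monomials $\mu$ in the base elements and the entries of $Z_1,Z_2,\dots$. Write $|\mu|$ for the number of factors, counted with multiplicity.

Fix a real parameter $\rho\ge0$, and put
$$w_0(j)=\max(j/2,\ j-\rho),\qquad \kappa=1/(4c+8).$$
Give each base element weight $\kappa$, and each entry of $Z_j$ weight $w_j=w_0(j)-1/4$. The weight $w(\mu)$ is the sum of the weights of the factors.

Let $S(W)\subseteq L$ be the $L_0$-span of the finitely many monomials of weight at most $W$, and let $H(W)=\dim S(W)$. For $W<0$ we have $H(W)=0$.

For the products in (c) we claim that $\sum w_{j_\nu}\le w_j-1/4$.

- If $t=0$, this holds because $w_j\ge1/4$.
- If $t=1$, it holds because $w_0$ has slope at least $1/2$.
- If $t\ge2$, it holds because $w_0$ is increasing and superadditive, being convex with $w_0(0)=0$.

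Since $(c+1)\kappa=1/4-\kappa$, it follows that, entrywise,
$$P_j\in S(w_j-\kappa),\qquad E_j\in S(w_j).\tag{2}$$

Order monomials by weight, breaking ties lexicographically. Call a monomial *standard* if its value in $L$ is not in the $L_0$-span of earlier monomials. Let $\mathcal B$ be the set of standard monomials. Those of weight at most $W$ form a basis of $S(W)$. Because the order respects multiplication, every divisor of a standard monomial is standard.

**Lemma 4.** There is a constant $C_1$, independent of $\rho$, such that for all real $W$ and $m\ge1$,
$$\#\{\mu\in\mathcal B: w(\mu)\le W,\ m\le|\mu|<2m\}\le C_1H(W-m/C_1).$$

*Proof.* Put $\eta=\varepsilon/(12C_0)$.

First consider the monomials with at least $\eta m$ base factors. Each is divisible by the $\lceil\eta m/N_0\rceil$-th power of some base element. Dividing by that power shows that there are at most $N_0H(W-\kappa\eta m/N_0)$ of them.

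Let $\mu_1,\dots,\mu_M$ be the remaining monomials. Substitute $Z_j=P_j+E_j$ in each one and expand. Write $\mu_a=\mu_a'+\mu_a''$, where $\mu_a'$ collects the terms with at least $\eta m$ factors of type $P$. By (2), every $\mu_a'$ lies in $S(W-\kappa\eta m)$. Let $h$ be the dimension of this space.

The expressions of the $\mu'_a$ in a basis of this space hold pointwise on a large set, with coefficients depending only on $n$. So Lemma 1(2) gives points $f^{(1)},\dots,f^{(M)}$ in a single $\mathcal L_n$ such that
$$\det\bigl(\mu_a(f^{(b)})\bigr)\ne0,\qquad \operatorname{rank}_K\bigl(\mu'_a(f^{(b)})\bigr)\le h.$$

Put $\beta=\lfloor\eta m\rfloor$. By (a), the values of $\delta^\beta\mu_a$ are polynomials of degree at most $3C_0mn$.

Each term of $\mu_a''$ has fewer than $\eta m$ base factors and fewer than $\eta m$ factors of type $P$. It therefore has at least $(1-2\eta)m$ factors of type $E$. By (a) and (b),
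$$\deg(\delta^\beta\mu_a'')\le2\eta C_0mn-(1-2\eta)\varepsilon mn\le-\varepsilon mn/2.$$
Subtracting gives $\deg(\delta^\beta\mu_a')\le3C_0mn$.

The determinant $\det\bigl((\delta^\beta\mu_a)(f^{(b)})\bigr)$ is a nonzero polynomial, so its degree is nonnegative. Expand it multilinearly using $\mu_a=\mu_a'+\mu_a''$. Every term that uses more than $h$ of the $\mu_a'$ vanishes. If $M>h$, we conclude that
$$0\le3C_0mn\,h-(M-h)\,\varepsilon mn/2.$$
In all cases $M\le(1+6C_0/\varepsilon)h$. None of $N_0,\kappa,\eta,C_0$ depends on $\rho$. ∎

### 3.5 The contradiction

Fix $0<\sigma<1$. Let $T\to\infty$, take $\rho=\sigma T$, and put
$$\Phi=\sum_{\mu\in\mathcal B}e^{-w(\mu)/T}.$$
This is finite, since the sum over all monomials is a convergent product. We will bound it from below and from above.

If a set of monomials has $\mathcal N(W)$ members of weight at most $W$, then its sum of $e^{-w/T}$ equals
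$$\frac1T\int_{-\infty}^\infty\mathcal N(W)e^{-W/T}\,dW.\tag{3}$$
Put $\varphi(y)=-\log(1-e^{-y})$. This function is positive and decreasing, satisfies $\varphi(y)\ge\log(1/y)$, and has $\int_0^\infty\varphi=\zeta(2)$.

**Lower bound.** Let $r'(j)$ be the transcendence degree of $L_0(Z_1,\dots,Z_j)$ over $L_0$. After adjoining the base elements, $Z_1,\dots,Z_j$ and $Y_0,\dots,Y_j$ generate the same field. So $|r'(j)-r(j+1)|\le N_0$, and $r'(j)/j\to\theta$ by Lemma 2(3).

Choose greedily an algebraically independent set containing $r'(j)-r'(j-1)$ entries of each $Z_j$. The monomials in this set are linearly independent, so their counting function is at most $H$. By (3),
$$\log\Phi\ge\sum_{j\ge1}\bigl(r'(j)-r'(j-1)\bigr)\,\varphi\bigl(w_0(j)/T\bigr).$$

The measures with mass $(r'(j)-r'(j-1))/T$ at $j/T$ converge to $\theta\,dy$ on compact intervals. Hence
$$\liminf_{T\to\infty}\frac{\log\Phi}T\ge\theta\int_0^\infty\varphi\bigl(\max(y/2,\,y-\sigma)\bigr)\,dy.$$
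The integral equals $2\int_0^\sigma\varphi+\int_\sigma^\infty\varphi=\zeta(2)+\int_0^\sigma\varphi$. Therefore
$$\liminf_{T\to\infty}\frac{\log\Phi}T\ge\theta\zeta(2)+\theta\sigma\log(1/\sigma).\tag{4}$$

**Upper bound.** By Lemma 4 and (3), the standard monomials with $m\le|\mu|<2m$ contribute at most $C_1e^{-m/(C_1T)}\Phi$ to $\Phi$. Sum this over $m=2^iC_2T$ for $i\ge0$. If $C_2$ is large enough in terms of $C_1$ alone, the total is at most $\Phi/2$. So the monomials with $|\mu|<C_2T$ contribute at least half of $\Phi$.

Define a second weight $\lambda$, equal to $1$ on base elements and to $j$ on entries of $Z_j$. Then $w(\mu)\ge\lambda(\mu)-(\rho+1)|\mu|$, and so
$$\Phi\le2e^{C_2(\sigma T+1)}\,\Psi,\qquad\text{where }\ \Psi=\sum_{\mu\in\mathcal B}e^{-\lambda(\mu)/T}.\tag{5}$$

Fix $Q$ as in §3.2. By (1) and Lemma 2(2), every monomial with $\lambda(\mu)\le W$ lies in the $L_0$-span of the products of the following two factors:

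- a monomial of degree $O(W)$ in a fixed finite set, consisting of the base elements, the entries of $\Lambda$, the $g_{ia}$ and the $1/s_g$;
- a monomial $\prod_\nu(D_{l_\nu}u_{b_\nu})^Q$ with $l_\nu\ge1$ and $Q\sum l_\nu\le W$.

Let $\pi(W)$ be the number of monomials of the second kind. Since $\mathcal B$ is linearly independent,
$$\#\{\mu\in\mathcal B:\lambda(\mu)\le W\}\le(W+2)^{O(1)}\pi(W)\qquad(W\ge0).$$
The implied constant may depend on $Q$ but not on $T$.

Fix $\xi>0$ and put $T'=(1+\xi)T$. For $W\ge0$ we have $(W+2)^{O(1)}e^{-W/T}\le T^{O(1)}e^{-W/T'}$. Applying (3) to the weight $\lambda$ gives
$$\log\Psi\le O(\log T)+r(Q)\sum_{l\ge1}\varphi(Ql/T')\le O(\log T)+\frac{r(Q)}Q\,\zeta(2)\,T'.$$
Let $T\to\infty$, then let $\xi\to0$, and then take the infimum over $Q$. Together with (5), this yields
$$\limsup_{T\to\infty}\frac{\log\Phi}T\le\theta\zeta(2)+C_2\sigma.\tag{6}$$

Comparing (4) and (6) gives $\theta\log(1/\sigma)\le C_2$. The constant $C_2$ does not depend on $\sigma$, so $\theta=0$. This contradicts Lemma 2(1). The Proposition and Theorem C are proved. ∎

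## 4. Proof of Theorem A

### Coordinates on a curve

Let $\pi:C\to\mathbb P^1$ have degree $d$, and put $H=\pi^*(\infty)$. Vector bundles on $\mathbb P^1$ split, so $\pi_*\mathcal O_C\cong\bigoplus_{i=1}^d\mathcal O(-e_i)$. Here $e_i\ge0$ because $H^0(C,-H)=0$. Taking Euler characteristics gives $\sum e_i=g+d-1$.

Let $O$ and $O_\infty$ be the integral closures of $k[x]$ and $k[x^{-1}]$ in $k(C)$. A splitting amounts to a *reduced basis*: a $k[x]$-basis $\omega_i$ of $O$ such that the $x^{-e_i}\omega_i$ form a $k[x^{-1}]$-basis of $O_\infty$. Then
$$H^0(C,aH)=\bigoplus_i k[x]_{\le a-e_i}\,\omega_i,\qquad \omega_i\omega_j=\sum_h m_{ij}^h\omega_h,\qquad\deg m_{ij}^h\le e_i+e_j-e_h.$$

So boundedly many equations over $k$ of bounded degree, in boundedly many unknowns from $H^0(C,aH)$ with $a=O(g+1)$, form a system of bounded complexity and height $O(g+1)$.

For any finite abelian group, the order of the $\ell\ell'$-torsion is at most the product of the orders of the $\ell$-torsion and the $\ell'$-torsion. We may therefore assume that $\ell$ is prime.

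### The case $\ell\ne p$

Put $a=4g+1$, $m=ad$ and $h=m+1-g$. For $\mathcal T\in\mathrm{Pic}^0(C)[\ell]$, let $\mathcal M=\mathcal T(aH)$, and fix an isomorphism $\mathcal M^{\ell}\cong\mathcal O(\ell aH)$. By Riemann–Roch, $h^0(\mathcal M)=h$.

A random section of $\mathcal M$ vanishes at a given closed point $P$ of degree $e\le m$ with probability at most $q^{-e/2}$. Indeed, if $m-e\ge2g-1$, the probability is $q^{-e}$. Otherwise $h^0(\mathcal M(-P))\le g$, and $h-g\ge m/2\ge e/2$.

There are at most $2dq^e$ closed points of degree $e$, and a nonzero section vanishes only at points of degree at most $m$. So $R$ independent random sections have a common zero with probability at most
$$2^{-R}+2d\sum_{e\ge1}q^{e(1-R/2)}.$$
Fix $R=R(d)$ making this at most $1/2$. Then at least $q^{Rh}/2$ tuples $s=(s_1,\dots,s_R)$ have no common zero.

Take unknowns $y_\alpha\in H^0(C,\ell aH)$, indexed by $\alpha\in\mathbb Z_{\ge0}^R$ with $|\alpha|=\ell$. Impose the Veronese equations
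$$y_\alpha y_\beta=y_{\alpha'}y_{\beta'}\qquad\text{whenever }\alpha+\beta=\alpha'+\beta'.$$
This system does not depend on $\mathcal T$. Each tuple $s$ without a common zero gives the solution $y_\alpha=s^\alpha$. This solution determines the map $(s_1:\dots:s_R):C\to\mathbb P^{R-1}$, hence $\mathcal M$ and $\mathcal T$. It also determines $s$ up to an $\ell$-th root of unity.

Its tangent space has dimension at most $Rh$. To see this, work on the open set where $s_i\ne0$. There the equations express every $y_\alpha$ as a regular function of the $R$ coordinates corresponding to $s_i^{\ell-1}s_1,\dots,s_i^{\ell-1}s_R$. The Jacobian of these coordinates with respect to $s$ is $\ell s_i^{R(\ell-1)}$, which is a unit. So on this open set, each tangent vector $v$ satisfies
$$s^\alpha+\tau v_\alpha\equiv(s+\tau\dot s)^\alpha\pmod{\tau^2}\quad\text{for all }\alpha$$
for a unique section $\dot s$ of $\mathcal M^{\oplus R}$. By uniqueness these sections glue to an element of $H^0(\mathcal M)^R$, which determines $v$.

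Theorem C now gives
$$|\mathrm{Pic}^0(C)[\ell]|\cdot\frac{q^{Rh}}{2\ell}\ll q^{Rh+\varepsilon g},$$
which is the required bound.

### The case $\ell=p$

We use two standard facts about the Cartier operator $\mathcal C$ [Se].

- The map $[D]\mapsto du/u$, where $\operatorname{div}u=pD$, embeds $\mathrm{Pic}^0(C)[p]$ in the regular differentials fixed by $\mathcal C$.
- Under Serre duality, $\langle\xi^p,\omega\rangle=\langle\xi,\mathcal C\omega\rangle^p$ for $\xi\in H^1(C,\mathcal O_C)$.

After composing the pairing with $\mathrm{Tr}_{k/\mathbb F_p}$, Frobenius and $\mathcal C$ are adjoint $\mathbb F_p$-linear maps. They therefore have equally many fixed vectors. So it suffices to count the Frobenius-fixed classes in
$$H^1(C,\mathcal O_C)=O[x^{-1}]/(O+O_\infty).$$

The elements $x^j\omega_i$ with $j\in\mathbb Z$ form a $k$-basis of $O[x^{-1}]$. Let $V_+$ be the span of those with $j\ge0$, let $V_0$ be the span of those with $-e_i<j<0$, and let $V_-$ be the span of the rest. Then $O+O_\infty=V_+\oplus V_-$. The fixed classes correspond to the solutions of
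$$\xi^p=\xi+u+v,\qquad(\xi,u,v)\in V_0\times V_+\times V_-.$$

With $e=\max e_i$, we have $\xi^p\in x^{-pe}O\cap x^{pe}O_\infty$. So we may restrict $u$ and $v$ to exponents $|j|\le pe$. Each coordinate is then a fixed power of $x$ times a polynomial with a prescribed degree bound. Clearing denominators gives a system of bounded complexity and height $O(g+1)$.

Its linearization is $\dot\xi+\dot u+\dot v=0$. This has only the zero solution, since the sum $V_0\oplus V_+\oplus V_-$ is direct. Theorem C with $t=0$ finishes the proof. ∎

## 5. Proof of Theorem B

Put $d=|G|$ and $n=\deg b$. Let $M/K$ be one of the extensions being counted, and identify its Galois group with $G$. Its curve, which need not be geometrically connected, gives a bundle $\mathcal E=\pi_*\mathcal O_C\cong\bigoplus\mathcal O(-e_i)$ with $e_i\ge0$, and reduced bases as in §4.

The discriminant divisor has degree $2\sum e_i$, which is at most $d(n+1)$ by tameness. So there are only $(n+2)^{O(1)}$ possible tuples $(e_i)$. Fix one, and let $t=\dim_k\mathrm{End}(\mathcal E)$.

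### The system

Take the following unknowns:

- structure constants $m_{ij}^h$ of degree at most $e_i+e_j-e_h$;
- coordinates of an identity element, of degree at most $-e_i$;
- for each $\gamma\in G$, a matrix $A_\gamma$ whose $(i,j)$ entry has degree at most $e_j-e_i$;
- a matrix $R$ with entries of degree at most $n+2\sum e_i$.

The equations say that the multiplication is commutative, associative and unital, that each $A_\gamma$ is an algebra endomorphism, and that
$$R\Gamma=bI.\tag{7}$$
Here $\Gamma$ is the Gram matrix of the trace form, whose entries are quadratic in the structure constants. The system has bounded complexity and height $O(n+1)$.

By tameness, $b$ times the inverse different of $O$ lies in $O$. So $b\Gamma^{-1}$ has polynomial entries. They meet the degree bound by Cramer's rule, since $\deg\Gamma_{ij}\le e_i+e_j$. Hence every reduced basis of $M$ gives a solution.

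The number of reduced bases is $|\mathrm{Aut}(\mathcal E)|\ge2^{-d}q^t$. Two bases giving the same solution differ by a $K$-automorphism of $M$, and the solution determines $M$. So each $M$ accounts for at least $q^t/(d2^d)$ solutions of its own. By Theorem C, it remains to show that their tangent spaces have dimension at most $t+1$.

### The tangent space

We may extend scalars to $\bar k$. A tangent vector is a solution over $\bar k[\tau]/(\tau^2)$. It deforms the multiplication to $yz+\tau\dot m(y,z)$, and each $\gamma$ to $\gamma+\tau\dot\gamma$. By the degree bounds, $\dot m$ and $\dot\gamma$ are bundle maps regular on all of $\mathbb P^1$.

An étale algebra has no nontrivial first-order deformations and no nonzero derivations. So there is a unique $\bar k(x)$-linear map $X:M\to M$ such that $1+\tau X$ carries the deformed algebra to the trivial deformation $M[\tau]$. It also carries $\gamma+\tau\dot\gamma$ to $\gamma$. Explicitly,
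$$\dot m(y,z)=yX(z)+zX(y)-X(yz),\qquad\dot\gamma=\gamma X-X\gamma.\tag{8}$$
The multiplication determines the identity element and $R$. Hence the map from tangent vectors to $X$ is linear and injective.

For $z\in\mathbb P^1(\bar k)$, let $O_z$ be the completed stalk of $\mathcal E$, with total ring of fractions $M_z$. Let $u$ be a local parameter on $\mathbb P^1$ at $z$. By (8), $X$ induces a $G$-equivariant, $\bar k[[u]]$-linear derivation
$$\partial_z:O_z\to M_z/O_z.$$
All the $\partial_z$ vanish exactly when $X\in\mathrm{End}(\mathcal E)$.

A derivation kills idempotents, and $G$ permutes the factors of $O_z$ transitively. So $\partial_z$ is determined by its restriction to one factor $\bar k[[s]]$, where $s^e=u$ and $p\nmid e$. That restriction is determined by $\partial_zs$, which is killed by $es^{e-1}$. In particular $\partial_z=0$ if $e=1$. If $e>1$, equivariance under the inertia group $s\mapsto\zeta s$ forces
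$$\partial_zs=\lambda_zs^{1-e}\quad\text{for some }\lambda_z\in\bar k.$$

Suppose $z$ is a finite branch point. Then $b$ is a unit times $u$. The relevant factor $O'$ of the deformed order $(1+\tau X)O_z[\tau]$ is generated over $\bar k[[u]][\tau]$ by
$$s'=s+\tau\lambda_zs^{1-e},\qquad\text{with }\ (s')^e=u+\tau e\lambda_z.$$
The trace dual of $O'$ is generated by $(s')^{1-e}$. Equation (7) says that $b$ times the trace dual lies in $O'$. So $O'$ contains
$$u(s')^{1-e}=s'-\tau e\lambda_zs^{1-e}.$$
Thus $\tau\lambda_zs^{1-e}\in O'$, which means that $\lambda_zs^{1-e}\in\bar k[[s]]$. Hence $\lambda_z=0$.

Only $\lambda_\infty$ can be nonzero, so the tangent space has dimension at most $t+1$. This proves Theorem B. ∎
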